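\documentclass[11pt]{amsproc}
\usepackage[margin=1.1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\numberwithin{equation}{subsection}
\theoremstyle{definition}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{proposition*}{Proposition}
\newtheorem*{lemma*}{Lemma}
\newtheorem*{remark*}{Remark}
\newtheorem{problem}{Problem}
\newtheorem{corollary}{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Fol}{Fol}
\DeclareMathOperator{\GL}{GL}

\title{The $\log(2k-1)$ Theorem in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the $\log(2k-1)$ theorem of Anderson, Canary, Culler and Shalen \cite{ACCS} from hyperbolic $3$-space to all complete manifolds with Ricci curvature bounded below. The inequality is optimal in each dimension, and its proof does not use tameness. It determines the least displacement of a discrete free group of rank $k$ acting on $\HH^n$ up to an absolute additive constant.
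\end{abstract}

\maketitle

\section{Introduction and main result}

\subsection{The $\log(2k-1)$ theorem}\label{classical}

Let $X$ be a complete Riemannian manifold. We call isometries $\gamma_1,\dots,\gamma_k$ of $X$ \emph{independent} if they freely generate a discrete subgroup of $\Isom(X)$. Independent isometries cannot all move the same point by a very small amount. For hyperbolic $3$-space there is a precise form of this principle, on which many estimates of volumes and Margulis numbers rest \cite{CS92,ACCS,ACS}.

\begin{theorem*}[Anderson--Canary--Culler--Shalen]
If $\gamma_1,\dots,\gamma_k$ are independent orientation-preserving isometries of $\HH^3$, then for every $x\in\HH^3$,
\[
\sum_{i=1}^k\frac{1}{1+e^{d(x,\gamma_ix)}}\leq\frac12 .
\]
In particular, some $\gamma_i$ moves $x$ by at least $\log(2k-1)$.
\end{theorem*}

The published proof depends on the deformation theory of Kleinian groups and on the tameness theorem. Neither is available in higher dimension or in variable curvature. The inequalities obtained there so far \cite{Hou,BM} lose a factor $2$ in the exponent when applied to a general free Kleinian group (see \S\ref{entropy}). This leaves the following problem.

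\begin{problem}\label{P1}
Find the $\log(2k-1)$ theorem for $\HH^n$, $n\geq4$, and for manifolds of variable curvature.
\end{problem}

A concrete form of the problem concerns the numbers
\[
\delta(n,k)=\inf\Big\{\max_{i}d(x,\gamma_ix)\ \Big|\ x\in\HH^n,\ \gamma_1,\dots,\gamma_k\in\Isom(\HH^n)\text{ independent}\Big\}.
\]

\begin{problem}\label{P2}
Estimate $\delta(n,k)$ uniformly in $n$ and $k$.
\end{problem}

\subsection{The visual measure of a half-space}\label{visual}

For $n\geq2$ and $r\geq 0$, put
\[
h_n(r)=\frac{\int_r^\infty(\cosh s)^{1-n}\,ds}{\int_{-\infty}^\infty(\cosh s)^{1-n}\,ds}.
\]
On the unit sphere $S^{n-1}$, the coordinate $\xi_1$ has density proportional to $(1-\xi_1^2)^{(n-3)/2}$. Substituting $\xi_1=\tanh s$, we see that $h_n(r)$ is the normalized measure of the cap $\{\xi_1\geq\tanh r\}$. This cap is the set of directions in which a point of $\HH^n$ sees a half-space at distance $r$. For example,
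\[
h_2(r)=\frac1\pi\arccos(\tanh r),\qquad h_3(r)=\frac1{1+e^{2r}}.
\]
The function $h_n$ decreases from $1/2$ to $0$. We write $r(n,k)$ for the solution of $h_n(r)=1/(2k)$.

\subsection{Main result}\label{main}

Our answer to Problem \ref{P1} is the following.

\begin{theorem*}
Let $X$ be a complete Riemannian manifold of dimension $n\geq2$ with $\Ric\geq-(n-1)$. If $\gamma_1,\dots,\gamma_k$ are independent isometries of $X$, then for every $x\in X$,
\begin{equation}\tag{$\star$}\label{star}
\sum_{i=1}^k h_n\big(\tfrac12\,d(x,\gamma_ix)\big)\leq\frac12 .
\end{equation}
The function $h_n$ is optimal: if it is increased at a single point of $(0,\infty)$, the statement becomes false for $X=\HH^n$.
\end{theorem*}

For $n=3$, inequality \eqref{star} is exactly that of \S\ref{classical}. So the $\log(2k-1)$ theorem holds on every complete $3$-manifold with $\Ric\geq-2$. No upper curvature bound is needed, and $X$ need not be simply connected.

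The theorem also answers Problem \ref{P2}, up to a bounded error.

\begin{corollary}\label{C1}
For all $n\geq 2$ and $k\geq2$,
\[
2\,r(n,k)\ \leq\ \delta(n,k)\ \leq\ 2\,r(n,k)+2\log(1+\sqrt2).
\]
\end{corollary}

Comparing growth rates gives only $\delta(n,k)\geq\log(2k-1)/(n-1)$. For fixed $n$, the corollary shows that $\delta(n,k)=2\log k/(n-1)+O_n(1)$, which is twice as large. For fixed $k$, the gain is a factor of order $\sqrt n$. In fact the dimension can be removed from the statement altogether. Let $\Phi$ denote the standard normal distribution function.

\begin{corollary}\label{C2}
Let $X$ be a complete Riemannian manifold of any dimension $n\geq 2$ with $\Ric\geq-K$, where $K>0$. If $\gamma_1,\dots,\gamma_k$ are independent isometries of $X$, then for every $x\in X$,
\[
\sum_{i=1}^k\Phi\big(-\tfrac12\sqrt K\,d(x,\gamma_ix)\big)\leq\frac12 .
\]
In particular, one of any two independent isometries moves $x$ by more than $1.34/\sqrt K$, and $\delta(n,2)\geq1.34/\sqrt{n-1}$.
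\end{corollary}

We will deduce \eqref{star} from an isoperimetric inequality valid for all discrete groups, free or not (\S\ref{transfer}). The argument is easiest to follow for $X=\HH^n$, and we give that case first, in \S\ref{hyperbolic}. Section \ref{ricci} supplies the one further estimate needed in variable curvature, and then gives two consequences for groups that are not free.

\subsection{Notation and conventions}

Manifolds are connected and have no boundary.
\begin{itemize}
\item $\Isom(X)$ carries the compact-open topology. If $\Gamma$ is a discrete subgroup, then $\{\gamma\in\Gamma\mid d(x,\gamma x)\leq R\}$ is finite for all $x$ and $R$.
\item For probability measures $m,m'$, we put $\|m-m'\|=\sup_B\,(m(B)-m'(B))$, with $B$ running over the Borel sets. This is also the supremum of $\int f\,dm-\int f\,dm'$ over Borel functions $0\leq f\leq1$. On a manifold, one may restrict to $f\in C_c^\infty$.
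\item $\Delta$ is the trace of the Hessian $\nabla^2$.
\end{itemize}

\section{A short history}

We recall the earlier results closest to ours and the origin of the tools we use.

\subsection{Dimensions two and three}

Culler and Shalen \cite{CS92} treated two generators, and Anderson, Canary, Culler and Shalen \cite{ACCS} any number. Both papers assume topological tameness and the absence of parabolics. The unconditional statement in \S\ref{classical} is due to Agol, Culler and Shalen \cite{ACS}, and uses the tameness theorem of Agol and of Calegari and Gabai \cite{Agol,CG}.

Their method carries the paradoxical decomposition of a free group over to a Patterson--Sullivan measure on the sphere at infinity. When this measure is the area measure, the inequality follows by comparison with round caps. The difficult part is the reduction to that case. The paradoxical decomposition and the extremal role of caps are also at the heart of our proof. The difference is that we decompose the space $X$ itself, so that no Patterson--Sullivan measure has to be identified.

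For free Fuchsian groups, the two-dimensional inequality was proved by He \cite{He}.

\subsection{Inequalities involving the entropy}\label{entropy}

Hou \cite{Hou} proved that
\begin{equation}\label{hou}
\sum_{i=1}^k\frac1{1+e^{D\,d(x,\gamma_ix)}}\leq\frac12
\end{equation}
in pinched negative curvature, where $D$ is the critical exponent of the group. In dimension three he recovered the inequality of \S\ref{classical} under further hypotheses on the limit set and the Poincar\'e series. Balacheff and Merlin \cite{BM} proved an inequality of the form \eqref{hou} without curvature assumptions, with $D$ the volume entropy.

Without more information about the group, one must take $D=n-1$ in $\HH^n$. The resulting inequality follows from \eqref{star}. Indeed, $\cosh(s+2r)\leq e^{2r}\cosh s$ gives $h_n(r)\geq e^{-2(n-1)r}(1-h_n(r))$. A direct count of orbit points also gives bounds of order $1/n$ \cite[Proposition 5.2]{CS12}. The lower bounds for $\delta(n,2)$ compare as follows.
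\[
\begin{array}{c|ccccc}
n&2&3&4&5&n\to\infty\\ \hline
(\log3)/(n-1)&1.098&0.549&0.366&0.274&\sim1.098/n\\
2\,r(n,2)&1.762&1.098&0.856&0.724&\sim1.348/\sqrt n
\end{array}
\]

\subsection{The Margulis constant in high dimension}\label{margulis}

Let $\mu_n$ be the Margulis constant of $\HH^n$; clearly $\mu_n\leq\delta(n,2)$. Belolipetsky's survey \cite{Bel} describes a construction, due to Kapovich, of two-generator free groups whose displacement tends to $0$ as $n\to\infty$, and states the rate $O(n^{-1/2})$. We have not verified this rate and do not use it. Corollary \ref{C2} shows that free groups cannot give a faster one. We do not determine the order of $\mu_n$ itself, since the short elements of a discrete group need not contain an independent pair.

\subsection{Comparison of heat kernels}\label{coupling}

Coupling by reflection, due on manifolds to Kendall \cite{Ken} and Cranston \cite{Cra}, bounds the total variation between heat distributions in terms of a lower Ricci bound. The sharp comparison with the space form is due to Kuwada and Sturm \cite{KS}. The estimate in \S\ref{resolvent} is a long-time form of their result. We include a proof, by the two-point maximum principle of Andrews and Clutterbuck \cite{AC}.

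\section{F\o lner constants of discrete groups}

Let $S$ be a finite subset of a group $\Gamma$. Its \emph{F\o lner constant} is
\[
\Fol(\Gamma,S)=\inf_A\ \frac1{|A|}\sum_{s\in S}|sA\setminus A|,
\]
where $A$ runs over the non-empty finite subsets of $\Gamma$.

\subsection{Free groups}\label{free}

Suppose that $S$ is a free basis of $\Gamma$ with $k$ elements. The edges $\{a,sa\}$, for $a\in\Gamma$ and $s\in S$, form a tree. Hence at most $|A|-1$ of them have both ends in $A$, and $\sum_s|sA\setminus A|\geq k|A|-(|A|-1)$. Therefore
\begin{equation}\label{tree}
\Fol(\Gamma,S)\geq k-1 .
\end{equation}

\subsection{From measures on $X$ to subsets of $\Gamma$}\label{transfer}

\begin{lemma*}
Let $X$ be a complete Riemannian manifold, $\Gamma$ a discrete subgroup of $\Isom(X)$, and $S\subset\Gamma$ a finite set. For every Borel probability measure $m$ on $X$,
\[
\Fol(\Gamma,S)\leq\sum_{s\in S}\|s_*m-m\| .
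\]
\end{lemma*}

\begin{proof}
Fix $o\in X$. For $z\in X$, let $N(z)$ be the set of $\gamma\in\Gamma$ minimizing $d(z,\gamma o)$. It is finite and non-empty, and $N(sz)=sN(z)$ for $s\in\Gamma$. Put $\chi_\gamma(z)=1/|N(z)|$ if $\gamma\in N(z)$, and $\chi_\gamma(z)=0$ otherwise. These Borel functions satisfy
\[
\sum_{\gamma\in\Gamma}\chi_\gamma=1,\qquad\chi_\gamma(sz)=\chi_{s^{-1}\gamma}(z).
\]
So $p(\gamma)=\int\chi_\gamma\,dm$ defines a probability on $\Gamma$, and $\int\chi_\gamma\,d(s_*m)=p(s^{-1}\gamma)$.

Given $s$, let $f$ be the sum of those $\chi_\gamma$ for which $p(s^{-1}\gamma)>p(\gamma)$. As $0\leq f\leq1$,
\[
\sum_\gamma\big(p(s^{-1}\gamma)-p(\gamma)\big)^+=\int f\,d(s_*m)-\int f\,dm\leq\|s_*m-m\| .
\]
We conclude with Namioka's level set argument. For $\tau>0$, the set $A_\tau=\{p>\tau\}$ is finite, and $\int_0^\infty|A_\tau|\,d\tau=1$. The left-hand side above equals $\int_0^\infty|sA_\tau\setminus A_\tau|\,d\tau$. Summing over $s$, we get
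\[
\sum_{s\in S}\|s_*m-m\|\geq\int_0^\infty\Fol(\Gamma,S)\,|A_\tau|\,d\tau=\Fol(\Gamma,S).\qedhere
\]
\end{proof}

The measure $m$ need bear no relation to $\Gamma$. We will choose it using the following property of an $n$-manifold $X$.

\begin{itemize}
\item[(H)] There are probability measures $m_x^j$ on $X$, for $x\in X$ and $j\geq1$, such that $g_*m_x^j=m_{gx}^j$ for all $g\in\Isom(X)$, and for all $x,y\in X$,
\[
\limsup_{j\to\infty}\|m_y^j-m_x^j\|\leq1-2h_n\big(\tfrac12d(x,y)\big).
\]
\end{itemize}

Applying the lemma to $m=m_x^j$ and letting $j\to\infty$ gives the next statement.

\begin{proposition*}
Suppose that $X$ is complete and satisfies (H). For every discrete subgroup $\Gamma$ of $\Isom(X)$, every finite $S\subset\Gamma$ and every $x\in X$,
\begin{equation}\label{general}
\Fol(\Gamma,S)\leq\sum_{s\in S}\Big(1-2h_n\big(\tfrac12d(x,sx)\big)\Big).
\end{equation}
\end{proposition*}

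For independent $\gamma_1,\dots,\gamma_k$, combining \eqref{tree} with \eqref{general} gives
\[
k-1\leq k-2\sum_ih_n\big(\tfrac12d(x,\gamma_ix)\big),
\]
which is \eqref{star}. It remains to establish (H) and the optimality of $h_n$.

\section{Proof of the main theorem for $\HH^n$}\label{hyperbolic}

\subsection{Large balls}

Let $m_x^j$ be the normalized volume on the ball of radius $j$ about $x$. These measures are equivariant. The estimate in (H) is trivial for $x=y$, so let $d(x,y)=2r>0$. Let $H_x$ and $H_y$ be the open half-spaces of points closer to $x$ and to $y$ respectively.

The density of $m_x^j$ is a non-increasing function of the distance to $x$. Hence $m_x^j\geq m_y^j$ on $H_x$, and the reverse inequality holds on $H_y$. The reflection in the bisector exchanges the two measures, so
\[
\|m_y^j-m_x^j\|=m_y^j(H_y)-m_x^j(H_y)=1-2\,m_x^j(H_y).
\]

Use polar coordinates $(\rho,\xi)\in(0,\infty)\times S^{n-1}$ about $x$, with $y$ in the direction $\xi_1=1$. For the point $z=(\rho,\xi)$, the law of cosines reads
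\[
\cosh d(z,y)=\cosh\rho\,\cosh2r-\xi_1\sinh\rho\,\sinh2r .
\]
Since $(\cosh2r-1)/\sinh2r=\tanh r$, it follows that
\begin{equation}\label{half}
H_y=\{\xi_1\tanh\rho>\tanh r\}.
\end{equation}
Under $m_x^j$, the direction $\xi$ is uniform and independent of $\rho$, and $\rho\to\infty$ in probability as $j\to\infty$. By \S\ref{visual}, $m_x^j(H_y)\to h_n(r)$. This proves (H), and with it \eqref{star}, for $X=\HH^n$.

\subsection{Schottky groups}\label{schottky}

Fix $x\in\HH^n$ and identify the sphere at infinity with the unit sphere at $x$. Let $C_1^\pm,\dots,C_k^\pm$ be $2k$ pairwise disjoint closed caps, where $C_i^+$ and $C_i^-$ both have measure $h_n(r_i)$, with $r_i>0$. By \eqref{half}, their convex hulls $H_i^\pm$ are closed half-spaces at distance $r_i$ from $x$. They are pairwise disjoint.

Let $\sigma_i$ be the reflection in $\partial H_i^-$, and let $\kappa_i$ be the reflection that fixes $x$ and exchanges $C_i^-$ with $C_i^+$. Then $\gamma_i=\kappa_i\sigma_i$ maps the complement of $H_i^-$ onto the interior of $H_i^+$. By ping-pong, every non-trivial reduced word in the $\gamma_i$ moves $x$ into one of the half-spaces. So the $\gamma_i$ are independent, and
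\[
d(x,\gamma_ix)=d(x,\sigma_ix)=2r_i .
\]

\subsection{Optimality of $h_n$}

Let $f\geq h_n$ be a function on $(0,\infty)$ such that \eqref{star} holds in $\HH^n$, for all $k$, with $f$ in place of $h_n$. Fix $r_1>0$ and $\varepsilon>0$. Let $C_1^+$ be the cap of measure $h_n(r_1)$ centered at the north pole. By Vitali's covering theorem, there are further closed caps $C_2^+,\dots,C_k^+$ in the open northern hemisphere such that all $k$ caps are disjoint and have total measure at least $1/2-\varepsilon$.

Let $C_i^-$ be the antipodal caps, and write $h_n(r_i)$ for the measure of $C_i^\pm$. For the group of \S\ref{schottky} we find
\[
\frac12\geq f(r_1)+\sum_{i\geq2}h_n(r_i)\geq f(r_1)-h_n(r_1)+\frac12-\varepsilon .
\]
As $\varepsilon$ is arbitrary, $f(r_1)=h_n(r_1)$. This is the last assertion of the theorem.

\subsection{Proof of Corollary \ref{C1}}

Write $r=r(n,k)$. If every $d(x,\gamma_ix)$ were less than $2r$, the sum in \eqref{star} would exceed $kh_n(r)=1/2$. This gives the lower bound.

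Let $\theta\in(0,\pi/2)$ be the angular radius of a cap of measure $1/(2k)$. Then $\cos\theta=\tanh r$, or equivalently $e^r=\cot(\theta/2)$. Fewer than $2k$ closed caps of radius $\theta$ cannot cover the sphere. We can therefore choose, one at a time, $2k$ points at mutual distances greater than $\theta$. The closed caps of radius $\theta/2$ about these points are disjoint. Their measure is $h_n(r')$, where
\[
e^{r'}=\cot(\theta/4)=e^r+\sqrt{1+e^{2r}}\leq(1+\sqrt2)\,e^r .
\]
By \S\ref{schottky}, $\delta(n,k)\leq2r'$, which gives the upper bound.

\section{The argument for other manifolds}\label{ricci}

In \S\S\ref{twopoint}--\ref{resolvent}, $X$ is a complete $n$-manifold with $\Ric\geq-(n-1)$. We verify (H), with resolvent kernels taking the place of balls. The ideas are those recalled in \S\ref{coupling}. We use two classical facts about complete manifolds whose Ricci curvature is bounded below.
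\begin{itemize}
\item The heat kernel $p_t(x,\cdot)$ has total mass $1$ \cite{Yau}.
\item There is a smooth proper function $w\colon X\to[0,\infty)$ with $\Delta w\leq C$ for some constant $C>0$ \cite[Ch.~I, Theorem 4.2]{SY}.
\end{itemize}
For a function $\varphi$ of one variable, we write
\[
\mathcal L\varphi(r)=\varphi''(r)+(n-1)\tanh r\cdot\varphi'(r).
\]

\subsection{A two-point estimate}\label{twopoint}

\begin{lemma*}
Let $\lambda,R>0$. Let $\varphi$ be a smooth function on $[0,R]$ with
\[
\varphi(0)=0,\qquad\varphi'>0,\qquad\varphi(R)>1,\qquad\mathcal L\varphi=-3\lambda .
\]
Let $u\colon X\to[0,1]$ be smooth with $|\Delta u|\leq\lambda$. Then $u(y)-u(x)\leq\varphi\big(\tfrac12d(x,y)\big)$ whenever $d(x,y)\leq2R$.
\end{lemma*}

\begin{proof}
Suppose not. For small $\varepsilon\in(0,\lambda/C)$, the function
\[
Z(x,y)=u(y)-u(x)-\varphi\big(\tfrac12d(x,y)\big)-\varepsilon w(x)
\]
takes a positive value on $\{d(x,y)\leq2R\}$. Since $w$ is proper and $u$ is bounded, $Z$ attains its maximum on this set, say at $(x,y)$. Write $d(x,y)=2r$. The maximum is positive, so the conditions $\varphi(0)=0$ and $\varphi(R)>1$ force $0<r<R$.

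Let $c\colon\R\to X$ be a unit speed geodesic with $c(-r)=x$ and $c(r)=y$. Let $e_1,\dots,e_n$ be a parallel orthonormal frame along $c$, with $e_n=c'$. Put
\[
Q_i=\nabla^2u(y)(e_i,e_i)-\nabla^2u(x)(e_i,e_i)-\varepsilon\nabla^2w(x)(e_i,e_i).
\]

For $i<n$, put $J(s)=\cosh s/\cosh r$ and consider the curves
\[
c_\tau(s)=\exp_{c(s)}\big(\tau J(s)e_i(s)\big),\qquad |s|\leq r .
\]
Their endpoints $x_\tau,y_\tau$ move along geodesics with initial velocity $e_i$. Their lengths $L_i(\tau)$ satisfy $L_i(0)=2r$ and $L_i'(0)=0$. The second variation formula, the Ricci bound and the equation $J''=J$ give
\[
\sum_{i<n}L_i''(0)\leq(n-1)\int_{-r}^r(J'^2+J^2)\,ds=2(n-1)\tanh r .
\]
Now $d(x_\tau,y_\tau)\leq L_i(\tau)$ and $\varphi$ is increasing. Hence
\[
\tau\mapsto u(y_\tau)-u(x_\tau)-\varphi\big(\tfrac12L_i(\tau)\big)-\varepsilon w(x_\tau)
\]
is a smooth function with a local maximum at $0$. This is so even if $y$ is in the cut locus of $x$. Thus $Q_i\leq\frac12\varphi'(r)L_i''(0)$, and
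\[
\sum_{i<n}Q_i\leq(n-1)\tanh r\cdot\varphi'(r).
\]

For $i=n$, take $x_\tau=c(-r-\tau)$ and $y_\tau=c(r+\tau)$. These points are at distance at most $2(r+\tau)$, and the same reasoning gives $Q_n\leq\varphi''(r)$. Adding up,
\[
-2\lambda-\varepsilon C\leq\Delta u(y)-\Delta u(x)-\varepsilon\Delta w(x)\leq\mathcal L\varphi(r)=-3\lambda .
\]
This contradicts $\varepsilon<\lambda/C$.
\end{proof}

\subsection{The resolvent kernels}\label{resolvent}

For $\lambda>0$, let $m_x^{(\lambda)}$ be the measure with density $\lambda\int_0^\infty e^{-\lambda t}p_t(x,\cdot)\,dt$. These are probability measures, and they are equivariant under $\Isom(X)$. If $f\in C_c^\infty(X)$ and $0\leq f\leq1$, then $u(x)=\int f\,dm_x^{(\lambda)}$ is smooth, takes values in $[0,1]$, and solves $\Delta u=\lambda(u-f)$. In particular $|\Delta u|\leq\lambda$.

Put $\varphi_0=1-2h_n$. Its derivative is a positive multiple of $(\cosh r)^{1-n}$. So $\mathcal L\varphi_0=0$, and $\varphi_0$ increases from $0$ to $1$. Let $\psi$ be the solution of $\mathcal L\psi=1$ with $\psi(0)=\psi'(0)=0$. It is non-negative, because $((\cosh r)^{n-1}\psi')'=(\cosh r)^{n-1}$.

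Fix $x,y\in X$ and $\eta>0$. Choose $R>\frac12d(x,y)$ with $(1+\eta)\varphi_0(R)>1$. For all small $\lambda$, the function
\[
\varphi=(1+\eta)\varphi_0-3\lambda\psi
\]
satisfies the hypotheses of \S\ref{twopoint} on $[0,R]$. Applying the lemma to $u$ and taking the supremum over $f$, we obtain
\[
\|m_y^{(\lambda)}-m_x^{(\lambda)}\|\leq(1+\eta)\,\varphi_0\big(\tfrac12d(x,y)\big)
\]
for all small $\lambda$. Since $\eta$ is arbitrary, the measures $m_x^j=m_x^{(1/j)}$ satisfy (H). Hence \eqref{general} and \eqref{star} hold for $X$, and the proof of the main theorem is complete.

\subsection{Proof of Corollary \ref{C2}}\label{gauss}

Because $\tanh s\leq s$ for $s\geq0$, the ratio of $(\cosh s)^{1-n}$ to $e^{-(n-1)s^2/2}$ increases with $|s|$. After both are normalized to probability densities, the first therefore has the larger tails. That is,
\[
h_n(r)\geq\Phi(-\sqrt{n-1}\,r)\qquad(r\geq0).
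\]
If $\Ric\geq-K$, multiplying all distances by $\sqrt{K/(n-1)}$ gives $\Ric\geq-(n-1)$. So \eqref{general} yields
\begin{equation}\label{gaussian}
\Fol(\Gamma,S)\leq\sum_{s\in S}\Big(1-2\Phi\big(-\tfrac12\sqrt K\,d(x,sx)\big)\Big).
\end{equation}
Together with \eqref{tree}, this proves the inequality of the corollary. For $k=2$, one of the two terms is at most $1/4$. The corresponding displacement is then at least $2\Phi^{-1}(3/4)/\sqrt K$, and $2\Phi^{-1}(3/4)=1.348\ldots$

\begin{remark*}
For large $k$, Corollary \ref{C2} gives $\max_i d(x,\gamma_ix)\geq(\sqrt8-o(1))\sqrt{(\log k)/K}$. This order is optimal. Take $X=\HH^n$ with $K=n-1=\lceil\log k\rceil$. For $r,s\geq0$ we have $\cosh(r+s)\geq\cosh r\cosh s$, so $h_n(r)\leq\frac12(\cosh r)^{1-n}$. It follows that $\cosh r(n,k)\leq e$, and Corollary \ref{C1} gives $\delta(n,k)<5.1$.
\end{remark*}

\subsection{Groups that are not free}

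We end with two applications of \eqref{gaussian} whose constants do not depend on $\dim X$. They use the following results.
\begin{itemize}
\item If a finite set $S$ generates an infinite group $\Gamma$, then the edge Cheeger constant of the Cayley graph is at least twice the first $\ell^2$-Betti number $\beta_1^{(2)}(\Gamma)$ (Lyons, Pichot and Vassout \cite{LPV}). In our notation this gives $\Fol(\Gamma,S)\geq\beta_1^{(2)}(\Gamma)$.
\item For every $D$ there is an integer $N(D)$ with the following property. If a finite symmetric subset $S\ni1$ of $\GL_D(\C)$ generates a group that is not virtually solvable, then two elements of $S^{N(D)}$ freely generate a free group (Breuillard \cite{Bre}).
\end{itemize}

\begin{corollary}\label{C3}
Let $X$ be a complete Riemannian manifold of dimension at least $2$ with $\Ric\geq-K$, where $K>0$. Let $\Gamma$ be a discrete subgroup of $\Isom(X)$, and let $x\in X$.
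\begin{enumerate}
\item If the finite set $S$ generates $\Gamma$, then
\[
\sum_{s\in S}d(x,sx)\geq\sqrt{2\pi/K}\;\beta_1^{(2)}(\Gamma).
\]
\item For every $D$ there is $\varepsilon(D)>0$, depending only on $D$, with the following property. The subgroup of $\Gamma$ generated by the elements that move $x$ by at most $\varepsilon(D)/\sqrt K$ has virtually solvable image under every homomorphism to $\GL_D(\C)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (1) is trivial for finite $\Gamma$. Otherwise it follows from \eqref{gaussian}, the first result above, and the bound $1-2\Phi(-a)\leq2a/\sqrt{2\pi}$ for $a\geq0$.

For (2), take $\varepsilon(D)=1.34/N(D)$. The set $S$ of elements in question is finite, symmetric, and contains $1$. If some image of $\langle S\rangle$ in $\GL_D(\C)$ were not virtually solvable, two elements of $S^{N(D)}$ would have images that freely generate a free group. These two elements would be independent, and each would move $x$ by at most $1.34/\sqrt K$. This contradicts Corollary \ref{C2}.
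\end{proof}

\end{document}
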